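\documentclass[10pt,twoside]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\ra{\rightarrow}
\def\ve{\varepsilon}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Volume Rigidity of $(\CC^*)^n$ and the Automorphism Groups of Homogeneous Stein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sloppy
\parindent0ex
\parskip1.2ex

\begin{abstract}\noindent
We prove that every holomorphic automorphism of $(\CC^*)^n$ preserves the Haar form up to sign. Hence $(\CC^*)^n$ does not have the density property. This completes the determination of the closed Lie algebra generated by the complete holomorphic vector fields on an affine homogeneous space.
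\end{abstract}

\section{Introduction}

Given a connected Stein manifold $X$, write $V_{\mathcal O}(X)$ for the Lie algebra of holomorphic vector fields on $X$ with the compact-open topology, and $V^c_{\mathcal O}(X)$ for the subalgebra generated by the complete ones (completeness in real time suffices). Huckleberry and Isaev \cite{HI} proved that $V^c_{\mathcal O}(X)$ is infinite-dimensional whenever $\dim X\ge2$ and a complex Lie group acts on $X$ holomorphically and transitively. The strongest conceivable conclusion would be that $V^c_{\mathcal O}(X)$ is dense in $V_{\mathcal O}(X)$, which is Varolin's \emph{density property} \cite{V}. We show that this conclusion fails in every dimension, and we find the exact closure of $V^c_{\mathcal O}(X)$ for all algebraic homogeneous Stein manifolds. Let
$$
\omega:=\frac{d\zeta_1\wedge\dots\wedge d\zeta_n}{\zeta_1\cdots\zeta_n}
$$
be the Haar form on $(\CC^*)^n$.

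\begin{theorem}\label{main}
Let $X$ be a connected affine homogeneous space of a complex linear algebraic group, with $n:=\dim X\ge2$.

{\rm (i)} If $X\simeq(\CC^*)^n$, then the closure of $V^c_{\mathcal O}(X)$ consists precisely of the vector fields of $\omega$-divergence zero. In particular, $X$ does not have the density property.

{\rm (ii)} In all other cases the closure of $V^c_{\mathcal O}(X)$ is $V_{\mathcal O}(X)$.
\end{theorem}

Part (ii) is due to Kaliman and Kutzschebauch \cite{KK2}, after earlier work in \cite{AL}, \cite{V}, \cite{TV}, \cite{KK1}, \cite{DDK}. Our contribution is part (i), the case that was left open. It was known that the divergence-free fields lie in the closure (see \cite{V}). The opposite inclusion comes from the following theorem.

\begin{theorem}\label{volume}
Every holomorphic automorphism $\varphi$ of $(\CC^*)^n$ satisfies $\varphi^*\omega=\pm\omega$.
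\end{theorem}

This has long been conjectured; see Section 2.1 of the survey \cite{FK}. It is recorded as open, already for $n=2$, in the recent papers \cite{ABFP} and \cite{LZ}. Anders\'en \cite{A} showed that complete \emph{algebraic} vector fields on $(\CC^*)^n$ preserve $\omega$. Nishimura \cite{N} classified the injective self-maps of $\CC^2$ that have constant Jacobian and preserve both axes, and these preserve $\omega$ too. Theorem \ref{volume} needs no growth or Jacobian assumption. We derive it from an analogue of Koebe's theorem.

\begin{theorem}\label{koebe}
For every $n\ge1$ there is a constant $K_n$ with the following property. If $F$ maps the unit ball of $\CC^n$ biholomorphically onto a Runge domain in $(\CC^*)^n$, and $F^*\omega=J\,dx_1\wedge\dots\wedge dx_n$, then $|J(0)|\le K_n$.
\end{theorem}

Restricting an embedding of $\CC^n$ to larger and larger balls, we obtain:

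\begin{corollary}\label{fb}
No Runge domain in $(\CC^*)^n$ is biholomorphic to $\CC^n$. In particular, every Runge Fatou--Bieberbach domain in $\CC^n$ meets $\{\zeta_1\cdots\zeta_n=0\}$.
\end{corollary}

Rosay and Rudin \cite{RR} asked whether $\CC^2$ can be mapped biholomorphically into $(\CC^*)^2$. Corollary \ref{fb} settles this for Runge images, and we do not settle it for other images. Injectivity alone is not enough for Theorem \ref{koebe}. Indeed, the linear map taking $(R,0)$ and $(iR,1/R)$ to the standard basis has determinant $1$ and embeds the ball of radius $R/2$ into $\CC^2/\ZZ^2\simeq(\CC^*)^2$. For homogeneous spaces of non-algebraic groups we decide the density property in dimension two (Remark \ref{surfaces}), but give no classification in higher dimensions.

The idea behind Theorem \ref{koebe} resembles degree reduction for polynomial automorphisms of the plane. Suppose that an embedded ball with large Jacobian has size $M$ in logarithmic coordinates. We show that shears and monomial maps reduce its size to a power of $\log M$, at the cost of a very small decrease of the radius. These maps do not change $|J|$, and iteration produces an embedding of bounded size. The shears need not be defined on the whole torus, so we work with a convexity condition weaker than the Runge property.

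Section \ref{methods} introduces this condition and contains the potential-theoretic estimates. The reduction is carried out in Section \ref{reduction}, and Theorems \ref{main} and \ref{volume} are deduced in Section \ref{final}.

\section{General Methods}\label{methods}

We identify $(\CC^*)^k$ with $T_k:=\CC^k/\ZZ^k$ by $\zeta_j=e^{2\pi iz_j}$, so that $\omega$ is a constant multiple of $dz_1\wedge\dots\wedge dz_k$. We use the flat metric on $T_k$. The vector $\im z\in\RR^k$ is well defined on $T_k$, and $T_0$ is a point. Maps into $\CC^k$ are also regarded as maps into $T_k$.

Let $B_r:=\{x\in\CC^n:|x|<r\}$. For a set $S$, let $S^{\ve}$ be its open $\ve$-neighborhood and $S^{-\ve}$ the set of points at distance greater than $\ve$ from its complement. The letters $C,c$ denote positive constants that depend only on $n$ and may change at each occurrence. The size parameters $W,\Lambda,M$ are always at least $16$, so constant factors can be absorbed into their powers.

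We abbreviate ``plurisubharmonic'' to ``psh'' and exclude the constant $-\infty$. For a psh function $u$, let $u_\ve$ be its regularization by a fixed smooth radial kernel, scaled so as to be positive exactly on the open ball of radius $\ve$. Let $\mu_\ve(p)$ be the mass of $\Delta u$ on the closed ball of radius $\ve$ about $p$. A \emph{majorant} of a psh function $v$ on $B_s$ is a pluriharmonic function $h\ge v$ on $B_s$. Its \emph{defect} is $\int_{B_s}(h-v)$.

We use four standard facts.

(F1) For $\ve\le10^{-3}$ and $\ve\le\rho\le50\ve$,
$$
|\partial\bar\partial u_\ve|\le\ve^{-C}\mu_\ve,\qquad
u_\rho-u_\ve\le\ve^{-C}\mu_\rho,\qquad
\mu_\rho\le\ve^{-C}(u_{2\rho}-u_\ve).
$$
For an open set $S$ we also have $\int_S(u_\ve-u)\le C\int_{S^\ve}\Delta u$ and $\int_{S^{-\ve}}\Delta u\le\ve^{-C}\int_S|u|$. (Differences of regularizations are convolutions of $\Delta u$ with non-negative kernels.)

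(F2) Let $\Omega$ be a pseudoconvex open subset of $\{z\in T_k:|\im z|<W\}$ or of the unit ball. If $\alpha$ is a smooth $\bar\partial$-closed $(0,1)$-form on $\Omega$ with $|\alpha|\le N$, then $\bar\partial g=\alpha$ has a solution on $\Omega$ with $|g|\le(W/\ve)^CN$ on $\Omega^{-\ve}$, $0<\ve<1$. This is H\"ormander's $L^2$ estimate \cite{H}, \cite{D} with weight $|\im z|^2/W^2$, followed by the interior estimate for $\bar\partial$.

Consequently, suppose that $v$ is a smooth real function, $\gamma$ is a real $1$-form with $|\gamma|\le N$, and $d^cv-\gamma$ is exact, where $d^c=i(\bar\partial-\partial)$. Then there is $\chi\in{\mathcal O}(\Omega)$ with $|v-\im\chi|\le(W/\ve)^CN$ on $\Omega^{-\ve}$. Indeed, $d^cv-\gamma=dv^*$ gives $\bar\partial(v+iv^*)=-i\gamma^{0,1}$.

(F3) Let $1/4\le s<s+\eta\le1$. A superharmonic function $\phi\ge0$ on $B_{s+\eta}$ satisfies the weak Harnack inequality $\int_{B_s}\phi\le C\eta^{-C}\phi(x)$ for all $x\in B_s$. A psh function on $B_{s+\eta}$ whose Laplacian has mass $m$ has a majorant on $B_s$ of defect at most $C\eta^{-C}m$. (For the latter, regularize and apply the Poincar\'e lemma and (F2).)

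(F4) Kiselman's minimum principle \cite{Ki}: if $u(w,t)$ is psh on $T_k\times\CC^l$ and independent of $\operatorname{Re}t$, then $\inf_tu(w,t)$ is psh on $T_k$ or identically $-\infty$.

Our convexity condition is modeled on the description of rational convexity by closed positive forms, due to Duval and Sibony \cite{DS}. Call a pseudoconvex open set $\Omega\subset T_k$ \emph{admissible} if every compact $K\subset\Omega$ has a \emph{barrier}. A barrier consists of an open set $U$ with $K\subset U\Subset\Omega$, a continuous psh function $\rho$ on $T_k$, and a pluriharmonic function $H$ near $\overline U$, such that $\rho<H$ on $K$ and $\rho>H$ on $\partial U$.

An equivalent condition is the \emph{extension property}: for every continuous psh function $v$ on $\Omega$ and every compact $K\subset\Omega$, there is a continuous psh function $u$ on $T_k$ with $u-v$ pluriharmonic near $K$. Given a barrier, take $u=\max(v+\sigma H,\sigma\rho)$ on $U$ and $u=\sigma\rho$ elsewhere, with $\sigma$ large. Conversely, take a continuous psh exhaustion $v$ that is negative on $K$, extend it from $\{v\le1\}$, and put $U=\{v<1\}$, $\rho=u$, $H=u-v$.

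Admissible sets have the following properties.

(P1) $T_k$ is admissible, and so is every pseudoconvex Runge open subset $\Omega'$ of an admissible set $\Omega$. For the exhaustion $v$ of $\Omega$ above can then be chosen with $\{v\le1\}\subset\Omega'$ (see \cite{H}, Theorem 5.1.6). This applies to sublevel sets of psh functions on $\Omega$, to their components, and to $\Omega^{-\ve}$.

(P2) If $\Omega\subset T_k$ is admissible, then so is $\Omega\times T_l$: add a large multiple of $\max(|\im t|-R,0)$ to $\rho$. The intersection of an admissible subset of $T_k\times T_l$ with a fiber $\{p\}\times T_l$ is admissible in $T_l$: restrict the barriers.

(P3) An automorphism of an admissible set $\Omega$ maps admissible subsets of $\Omega$ to admissible sets. To see this, apply the extension property first for the subset and then for $\Omega$.

A holomorphic map $F:B_r\ra\CC^n$ is \emph{admissible} if, as a map into $T_n$, it is injective and has admissible image. By (P1) its restrictions to smaller balls are admissible. Also by (P1), Theorem \ref{koebe} is a special case of the following statement.

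\begin{theorem}\label{general}
Every admissible map $F:B_1\ra\CC^n$ satisfies $|\det F'(0)|\le C$.
\end{theorem}

The proof is by induction on $n$. Until the end of Section \ref{reduction} we assume the theorem in all dimensions less than $n$; for $n=1$ nothing is assumed. In the rest of this section,
\begin{equation}\label{standing}
F:B_r\ra\CC^n\ \hbox{is admissible},\quad 1/2\le r\le1,\quad |\det F'|\ge1\ \hbox{on}\ B_r,
\end{equation}
and $w$ denotes the first $k$ components of $F$. The induction hypothesis is used only in the next lemma.

\begin{lemma}\label{rank}
Let $k\ge1$ and $j:=|dw_1\wedge\dots\wedge dw_k|$. Every ball of radius $\eta$ in $B_r$ contains a point where $j\ge c\eta^{2n}$.
\end{lemma}

\begin{proof}
We may assume that $l:=n-k\ge1$. Let $S$ be the supremum of $j$ on the ball, and suppose that $S\le(c\eta)^{2l}$ with $c$ small. Put $\rho(x):=j(x)^{1/(2l)}>0$. Starting at the center, pass from $x$ to a point within distance $\rho(x)$ where $j>2j(x)$, for as long as this is possible. The radii grow geometrically, so their sum is at most $CS^{1/(2l)}<\eta$. The process therefore stays in the ball and stops. We obtain a point $x_*$ such that $j\le2j(x_*)$ on the ball of radius $\rho:=\rho(x_*)$ about $x_*$.

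By the Cauchy estimates for $dw_1\wedge\dots\wedge dw_k$, the spaces $\ker dw$ are close to $\ker dw(x_*)$ on a ball of radius $c\rho$. Hence the fiber of $w$ through $x_*$ contains a graph over a ball of radius $c\rho$ in $\ker dw(x_*)$. This graph is a component of the intersection of $\{w\equiv w(x_*)\bmod\ZZ^k\}$ with a product of two balls. By (P1) and (P2), the last $l$ components of $F$ map it injectively onto an admissible subset of $T_l$. Parametrized by the unit ball, this map has Jacobian of modulus $(c\rho)^l|\det F'(x_*)|/j(x_*)\ge c\,j(x_*)^{-1/2}$ at the center. Theorem \ref{general} in dimension $l$ gives $j(x_*)\ge c$.
\end{proof}

\begin{lemma}\label{thick}
Let $k\ge1$, $1/4\le s<s'\le r$, $s'-s\ge1/W$, and $|w|\le W$ on $B_{s'}$. There is $C_0=C_0(n)$ such that the following holds for $0<\ve\le W^{-C_0}$.

{\rm (a)} Every $x\in B_s$ lies in a closed affine disc in $B_{s'}$ with this property: for each point $x'$ of its boundary circle there is a holomorphic map $\sigma:\{|z|\le\ve\}\ra B_{s'}$ with $\sigma(0)=x'$ and $w(\sigma(z))=w(x')+z$.

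{\rm (b)} Let $u$ be psh on $T_k$, and let $h$ be a majorant of $u\circ w$ on $B_{s'}$ of defect at most $N$. Then $\int u(w(x)+z)\,d\nu(z)\le h(x)$ on $B_s$ for every probability measure $\nu$ on $\{|z|\le\ve\}$ that is invariant under $z\mapsto e^{i\theta}z$.

{\rm (c)} In the situation of {\rm (b)}, we have $0\le h-u_\ve\circ w\le\ve^{-C}N$ and $\mu_\ve\circ w\le\ve^{-C}N$ on $B_s$.
\end{lemma}

\begin{proof}
Put $\eta:=1/(100W)$. By Lemma \ref{rank}, some $k\times k$ minor of $w'$ has modulus at least $W^{-C}$ at a point $x_*$ with $|x_*-x|<\eta$. Take a complex line through $x_*$ and $x$. On the disc of radius $50\eta$ about $x_*$ in this line, the minor is bounded by $W^C$. The minimum modulus theorem (\cite{Le}, Chapter I, Theorem 11) gives a circle about $x_*$, of radius between $\eta$ and $2\eta$, on which its modulus is at least $W^{-C}$. The first and second derivatives of $w$ are bounded by $W^C$ within distance $\eta$ of this circle. The inverse function theorem now gives (a).

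At a point $x'$ of the circle, the integral in (b) is at most $\int h\circ\sigma\,d\nu=h(x')$. The maximum principle on the disc gives (b).

For (c), increase $C_0$ so that (b) holds for $2\ve$ on the ball of radius $(s+s')/2$. On that ball $\phi:=h-u_\ve\circ w$ is non-negative and has integral at most $N$. By (F1),
$$
\mu_\ve\circ w\le\ve^{-C}(u_{2\ve}-u_\ve)\circ w\le\ve^{-C}\phi,
\qquad
-\Delta\phi\le\ve^{-C}\mu_\ve\circ w\le A^2\phi,
$$
where $A=\ve^{-C}\ge2W$. Thus $\phi(x)e^{A\tau}$ is subharmonic in $(x,\tau)$, $\tau\in\RR$. The mean value inequality on balls of radius $1/A$ gives $\phi\le CA^{2n}N$ on $B_s$.
\end{proof}

The next definition describes when a psh function that is almost pluriharmonic along $w$ can be turned into a shear. Let $b\le r-1/\Lambda$. We say that $w$ is \emph{$(b,\Lambda)$-controlled on $B_r$} if $|w|\le\Lambda$ on $B_r$ and the following holds. Whenever $u$ is psh on $T_k$ and $u\circ w$ has a majorant $h$ on $B_{r-1/\Lambda}$ of defect at most $N$, there are an admissible set $\Omega\subset T_k$ and a holomorphic map $\psi:\Omega\ra T_1$ with
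$$
w(B_b)^{1/\Lambda}\subset\Omega\subset\{|\im z|<2\Lambda\},
\qquad
\int_\Omega|u-\im\psi|\le\Lambda(1+N).
$$
This property persists when $\Lambda$ is increased or $b$ is decreased. It holds trivially for $k=0$.

From now on $\delta\in(0,1/16]$ measures the decrease of the radius that we allow. If $\Lambda\ge1/\delta$ and $b-\delta\ge1/2$, then in the definition above
\begin{equation}\label{close}
|h-\im\psi\circ w|\le\Lambda^C(1+N)\quad\hbox{on}\ B_{b-\delta/2}.
\end{equation}
Indeed, for $\ve=\Lambda^{-C}$ both functions are that close to $u_\ve\circ w$. For $h$ this is Lemma \ref{thick}(c), and for $\im\psi$ it follows from $(\im\psi)_\ve=\im\psi$. When $k=0$, the mean value property of $h$ replaces Lemma \ref{thick}(c), here and below.

We first obtain control with an exponential constant. The underlying principle, that a region where a closed positive current has small mass is nearly pseudoconvex, is akin to Oka's inequality \cite{FS}.

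\begin{proposition}\label{crude}
If $|w|\le W$ on $B_r$, $W\ge1/\delta$ and $r-2\delta\ge1/2$, then $w$ is $(r-2\delta,\exp(W^C))$-controlled on $B_r$.
\end{proposition}

\begin{proof}
Let $k\ge1$, and let $u\circ w$ have a majorant of defect at most $N$ on $B_{r-\delta}$. Put $K:=w(B_{r-2\delta})$. By Lemma \ref{thick}(c) we can fix $\ve=W^{-C}$ with $\mu_{40\ve}\le W^CN$ on $K$. Choose an integer $d\le W^C$ that exceeds the cardinality of every $\ve/2$-separated subset of $\{|\im z|\le W+2\}$. Put $N_j:=P^{3j}(1+N)$, where the large number $P$ will be chosen at the end. No constant $C$ below depends on $P$.

Add to $u$ so large a multiple of $\max(|\im z|-W-1,0)^2$ that $\mu_{4\ve}\ge N_{d+1}$ for $|\im z|\ge W+2$. This does not change $u$ on $\{|\im z|<W+1\}$. The closed sets $Z_j:=\{\mu_{4\ve}\ge N_j\}$ decrease with $j$. For some $1\le j\le d$, every point of $Z_j$ is within $\ve$ of $Z_{j+1}$. Otherwise we could pick $p_j\in Z_j$ at distance greater than $\ve$ from $Z_{j+1}$ for each $j$, and these $d$ points would be $\ve$-separated and lie in $\{|\im z|<W+2\}$. Fix such a $j$ and put $U:=T_k\setminus Z_j$. Then
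$$
K^{3\ve}\subset U\subset\{|\im z|<W+2\},\qquad
\mu_{4\ve}<N_j\ \hbox{on}\ U,\qquad
\mu_{5\ve}\ge P^3N_j\ \hbox{on}\ \partial U.
$$

By (F1), the smooth function
$$
\Xi:=u_{10\ve}-u_\ve+W^CN_j|\im z|^2
$$
is psh on $U$ for a suitable $C$. It is at most $W^CN_j$ on $K^{3\ve}$ and at least $W^{-C}P^3N_j$ on $\partial U$. So if $P\ge W^C$, the set $\Omega_1:=\{p\in U:\Xi(p)<P^2N_j\}$ is pseudoconvex and $K^{3\ve}\subset\Omega_1\Subset U$. On $\partial\Omega_1$ we have $\Xi=P^2N_j$, and hence $\mu_{10\ve}\ge W^{-C}P^2N_j$. Put $\Omega_2:=\Omega_1^{-\ve}$. The same lower bound holds for $\mu_{11\ve}$ on $\partial\Omega_2$, so
\begin{equation}\label{barrier}
u_{22\ve}-u_\ve\ge W^{-C}P^2N_j\quad\hbox{on}\ \partial\Omega_2.
\end{equation}

We claim that there is a holomorphic map $\psi:\Omega_1\ra T_1$ with
\begin{equation}\label{cousin}
|u_\ve-\im\psi|\le P_0N_j\quad\hbox{on}\ \Omega_2,\qquad P_0=\exp(W^C).
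\end{equation}
Take a maximal $\ve/2$-separated subset of $\Omega_1$, and let $D_\alpha$ be the balls of radius $\ve$ about its points. On the concentric balls of radius $3\ve$ we have $|\partial\bar\partial u_\ve|\le W^CN_j$. By the Poincar\'e lemma and (F2), on the concentric balls of radius $2\ve$ there are holomorphic functions $g_\alpha$ with $|u_\ve-\im g_\alpha|\le W^CN_j$. Hence on $D_\alpha\cap D_\beta$ the function $g_\alpha-g_\beta$ is within $W^CN_j$ of a real constant $\tau_{\alpha\beta}=-\tau_{\beta\alpha}$. The \v Cech coboundary of $\tau$ is bounded by $W^CN_j$.

The coboundary operator is a matrix with entries $0,\pm1$ and at most $d^2$ columns, so all its minors are at most $\exp(W^C)$ in modulus. Choose a non-zero minor of maximal order. Round the coordinates of $\tau$ outside its columns to integer multiples of this minor, and solve the cocycle equations for the other coordinates. By Cramer's rule we get an \emph{integer} cocycle $\kappa$ with $|\tau-\kappa|\le\exp(W^C)N_j$.

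The holomorphic cocycle $g_\alpha-g_\beta-\kappa_{\alpha\beta}$ is therefore bounded by $\exp(W^C)N_j$. Using a partition of unity with gradients at most $W^C$, together with (F2), write it as $\tilde g_\alpha-\tilde g_\beta$. Here $\tilde g_\alpha$ is holomorphic on $D_\alpha\cap\Omega_1$ and bounded by $\exp(W^C)N_j$ on $D_\alpha\cap\Omega_2$. Then $\psi:=g_\alpha-\tilde g_\alpha\bmod\ZZ$ satisfies (\ref{cousin}).

Now take $P:=W^CP_0$ with $C$ large. By (\ref{barrier}) and (\ref{cousin}), the set
$$
\Omega_3:=\{p\in\Omega_2:u_{22\ve}(p)-\im\psi(p)<PN_j\}
$$
contains $K^\ve$ and is relatively compact in $\Omega_2$. It is admissible, with barriers given by $\rho=u_{22\ve}$ and $H=\im\psi+\hbox{const}$ on smaller sublevel sets. Put $\Omega:=\Omega_3\cap\{|\im z|<W+1\}$. By (F1) and (\ref{cousin}),
$$
\int_\Omega|u-\im\psi|\le W^CP_0N_j\le\exp(W^C)(1+N),
$$
since $j\le d\le W^C$.
\end{proof}

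The main result of this section is a dichotomy. Either one more coordinate can be made logarithmically small, or control extends to the next coordinates with a polynomial constant.

\begin{proposition}\label{dichotomy}
Let $t$ consist of the $l\ge1$ components of $F$ that follow $w$, and put $f:=(w,t)$. Suppose that $w$ is $(b,\Lambda)$-controlled on $B_r$, $b-\delta\ge1/2$, $1/\delta\le\Lambda\le M$, and $|t|\le M$ on $B_r$. Put $L:=\Lambda\log M$. After applying to $t$ a matrix in $GL_l(\ZZ)$ with entries of modulus at most $M^C$, one of the following holds.

{\rm (i)} On $B_{b-\delta}$ one can replace $t_1$ by a holomorphic function bounded by $L^C$, so that $F$ stays admissible and $\det F'$ does not change.

{\rm (ii)} $k+l<n$, and $f$ is $(b-\delta,M^C)$-controlled on $B_r$.
\end{proposition}

\begin{proof}
Put $a:=r-1/\Lambda$. For a pluriharmonic function $h$ on $B_a$, let $q(h)$ be the infimum of $\int_{B_a}(h-A\circ w)$ over all psh functions $A$ on $T_k$ with $A\circ w\le h$ on $B_a$. The functional $q$ is subadditive and positively homogeneous. Hence
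$$
\|\xi\|:=\inf\{q(h_1)+q(h_2):h_1-h_2=\xi\cdot\im t\},\qquad\xi\in\RR^l,
$$
is a seminorm. We have
\begin{equation}\label{norm}
M^{-C}|\xi|\le\|\xi\|\le CM|\xi|.
\end{equation}
The upper bound is obtained with constant functions $A$. For the lower bound, Lemma \ref{thick}(c) shows that $\xi\cdot\im t$ oscillates by at most $M^C\|\xi\|$ on each fiber of $w$ in $B_{1/2}$. On the other hand, Lemma \ref{thick}(a) for $f$ gives two points of $B_{1/2}$ at which $w$ agrees and $t$ differs by $iM^{-C}\xi/|\xi|$.

Choose a reduced basis $\lambda_1,\dots,\lambda_l$ of $\ZZ^l$ for this norm (approximate the norm by a Euclidean one and use \cite{LLL}). With $e_i$ the standard basis, it satisfies
$$
\|\lambda_1\|\le\dots\le\|\lambda_l\|\le C\max_i\|e_i\|,\qquad
\Bigl\|\sum\xi_i\lambda_i\Bigr\|\ge c\sum|\xi_i|\,\|\lambda_i\|.
$$
By (\ref{norm}), $|\lambda_i|\le M^C$. Replace $t$ by $(\lambda_1\cdot t,\dots,\lambda_l\cdot t)$. In the new coordinates $|t|\le M^C$ and
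\begin{equation}\label{width}
\|\xi\|\ge cQ|\xi|\quad\hbox{for all}\ \xi\in\RR^l,\qquad Q:=\|e_1\|.
\end{equation}
We distinguish two cases, using a constant $C_1=C_1(n)$ that will be fixed in 2.1 below.

{\bf Case 1.} Suppose that $Q\le L^{C_1}$. Write $\im t_1=h_1-h_2$ with $q(h_1),q(h_2)<2Q$. Control of $w$ gives maps $\psi_i:\Omega_i\ra T_1$, $i=1,2$. By (\ref{close}), the function
$$
\tilde t_1:=t_1-\psi_1\circ w+\psi_2\circ w
$$
satisfies $|\im\tilde t_1|\le L^C$ on $B_{b-\delta/2}$. Lift it to $\CC$ so that $|\operatorname{Re}\tilde t_1(0)|\le1$. Then $|\tilde t_1|\le L^C$ on $B_{b-\delta}$. The passage from $t_1$ to $\tilde t_1$ consists of two shears of Jacobian $1$, which are automorphisms of the sets $\Omega_i\times T_{n-k}$. By (P2) and (P3) we obtain (i).

{\bf Case 2.} Suppose that $Q>L^{C_1}$. Put $r_1:=r-1/(2\Lambda)$ and $r_2:=r-1/(4\Lambda)$. Fix $\ve=M^{-C}<1/(10\Lambda)$ so that Lemma \ref{thick} applies to $f$, with $10\ve$ in place of $\ve$, for the pairs of radii $(r_1,r_2)$ and $(b-\delta,b-\delta/2)$.

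Let $u$ be psh on $T_{k+l}$, and let $h$ be a majorant of $u\circ f$ on $B_{r_2}$ of defect at most $N$. Average $u_\ve$ over the real translations in the last $l$ variables. The result is a smooth psh function $\bar u(w,y)$, convex in $y=\im t$. Define
$$
g(x,y):=\bar u\bigl(w(x),\im t(x)+y\bigr),
$$
and let $G_s(y)$ be the mean of $g(\cdot,y)$ over $B_s$. Finally, put
$$
R:=l+1,\qquad m:=\int_{|y|<2R}\Delta G_a(y)\,dy.
$$

{\bf 2.1.} We claim that
\begin{equation}\label{key}
m\le N.
\end{equation}
We first bound the mass of $g$ in the $x$-directions in terms of $m$ and $N$. We then use (\ref{width}) to bound $m$ by a small multiple of that mass.

For $z\in\CC^l$ let $\Phi_s(z)$ be the mean of $u_\ve(w(x),t(x)+z)$ over $x\in B_s$. This function is psh and periodic in $z$ and increasing in $s$. Its average over $\operatorname{Re}z$ is $G_s(\im z)$. Let $\Psi(s,\rho)$ be the mean of $\Phi_s$ over $\{|z|<\rho\}$. Since $\Psi(|\sigma_1|,|\sigma_2|)$ is psh in $(\sigma_1,\sigma_2)$, the function $\Psi$ is convex in $(\log s,\log\rho)$. By Lemma \ref{thick}(b) and the definition of the defect,
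$$
\Psi(r_1,\ve)\le h(0)\le\Psi(a,2R)+CN.
$$
Define $\theta\in(0,1)$ by $(2R)^{1-\theta}\ve^\theta=R$, and put $a_1:=a^{1-\theta}r_1^\theta$. Then $\theta\ge c/\log M$, so $a_1-a\ge c/L$. Convexity gives $\Psi(a_1,R)\le\Psi(a,2R)+CN$. By periodicity, $\Delta\Phi_a$ has mass at most $Cm$ on $\{|z|<2R\}$, so $\Psi(a,2R)-\Psi(a,R)\le Cm$. Therefore
$$
\Psi(a_1,R)-\Psi(a,R)\le C(m+N).
$$
The function $\Phi_{a_1}-\Phi_a$ is non-negative, and the ball $\{|z|<R\}$ contains $[0,1]^l+i\{|y|<1\}$. Hence $\int_{|y|<1}(G_{a_1}-G_a)\le C(m+N)$. By convexity in $y$, the mean of $G_{a_1}$ over $\{|y|<1\}$ is at least $G_{a_1}(0)$, and the mean of $G_a$ is at most $G_a(0)+Cm$. Thus
$$
G_{a_1}(0)-G_a(0)\le C(m+N).
$$
Since
$$
\frac{d}{ds}G_s(0)=c\,s^{-2n-1}\int_{B_s}(s^2-|x|^2)\,\Delta_xg(x,0),
$$
the mass of $\Delta_xg(\cdot,0)$ on $B_{(a+a_1)/2}$ is at most $L^C(m+N)$. Put $a_2:=(3a+a_1)/4$. By (F3) there is a majorant $h_0$ of $g(\cdot,0)$ on $B_{a_2}$ such that $e:=h_0-g(\cdot,0)\ge0$ satisfies
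\begin{equation}\label{horizontal}
\int_{B_{a_2}}e\le L^C(m+N).
\end{equation}

For $\xi\in\RR^l$ put
$$
A_\xi(w):=\inf_{y\in\RR^l}\bigl(\bar u(w,y)-\xi\cdot y\bigr),\qquad
h_\xi:=h_0-\xi\cdot\im t.
$$
Taking $y=\im t(x)$ shows that $A_\xi\circ w\le h_\xi$ on $B_{a_2}$. Fix $x\in B_a$ and $y$ with $|y|\le2R$, and let $\xi:=\nabla_yg(x,y)$ and $\xi_0:=\nabla_yg(x,0)$. By convexity, the infimum defining $A_\xi(w(x))$ is attained at $\im t(x)+y$. Hence $A_\xi$ is psh by (F4), and
\begin{equation}\label{legendre}
(h_\xi-A_\xi\circ w)(x)=h_0(x)-g(x,y)+\xi\cdot y\le e(x)+(\xi-\xi_0)\cdot y.
\end{equation}
The weak Harnack inequality gives $q(h_\xi)\le L^C(e(x)+|\xi-\xi_0|)$. The same argument with $y=0$ gives $q(h_{\xi_0})\le L^Ce(x)$. As $h_{\xi_0}-h_\xi=(\xi-\xi_0)\cdot\im t$, we conclude from (\ref{width}) that
$$
cQ|\xi-\xi_0|\le\|\xi-\xi_0\|\le L^C\bigl(e(x)+|\xi-\xi_0|\bigr).
$$
None of these constants depends on $C_1$. So for large $C_1$,
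$$
|\nabla_yg(x,y)-\nabla_yg(x,0)|\le L^CQ^{-1}e(x),\qquad x\in B_a,\quad|y|\le2R.
$$
Apply the divergence theorem on $\{|y|<2R\}$, average over $x\in B_a$, and use (\ref{horizontal}). The result is $m\le L^CQ^{-1}(m+N)$. We fix $C_1$ so large that the factor $L^CQ^{-1}$ is at most $1/2$. This proves (\ref{key}).

{\bf 2.2.} We show that $k+l<n$. Otherwise $f=F$. Choose $r_3\in(r_2,r)$. By the extension property there is a continuous psh function $u$ on $T_n$ such that
$$
u\circ F-\max(|x|^2-r_2^2,0)
$$
is pluriharmonic on $B_{r_3}$. For this $u$ we may take $N=0$, so $m=0$ by (\ref{key}). The Laplacian $\Delta_tu_\ve$ in the last $l$ variables is continuous and non-negative. It therefore vanishes along the loop $F(0)+(0,\dots,0,\tau)$, $0\le\tau\le1$.

This loop is not contractible in $T_n$, so it leaves the embedded ball $F(B_{r_3})$. It thus passes through a point $F(x)$ with $r_2<|x|<r_3$. Near that point $u$ is strictly psh, so $\Delta_tu_\ve>0$ there. This is a contradiction.

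{\bf 2.3.} It remains to prove that $f$ is controlled, so we return to a general $u$. By (\ref{key}) and (\ref{horizontal}) there is $x\in B_a$ with $e(x)\le M^CN$. Put $\beta:=\nabla_yg(x,0)$. By (\ref{legendre}) and (F3), $h_\beta$ is a majorant of $A_\beta\circ w$ on $B_a$ of defect at most $M^CN$. Let $\Omega$ and $\psi$ be given by the control of $w$, applied to $A_\beta$. Consider the psh function
$$
v(w,t):=\bar u(w,\im t)-\beta\cdot\im t-\im\psi(w)
$$
on $\Omega\times T_l$. By the definition of $A_\beta$,
\begin{equation}\label{lower}
v\ge A_\beta-\im\psi,\qquad\int_\Omega|A_\beta-\im\psi|\le M^C(1+N).
\end{equation}
By (\ref{close}), on $B_{b-\delta/2}$ we have
$$
v\circ f\le h_\beta-\im\psi\circ w<N_1:=M^C(1+N).
$$
Lemma \ref{thick}(a) and the maximum principle for $x\mapsto v(f(x)+z)$ then give $v<N_1$ on $f(B_{b-\delta})^{10\ve}$. So this neighborhood lies in
$$
\Omega_1:=\{(w,t)\in\Omega\times T_l:v<N_1,\ |\im t|<M^C\}.
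$$
The set $\Omega_1$ is admissible by (P1) and (P2). It is invariant under real translations in $t$, and so are the sets $\Omega_1^{-\eta}$. By (\ref{lower}), $\int_{\Omega_1}|v|\le M^CN_1$.

By (F1), $\Delta\bar u=\Delta v$ has mass at most $M^CN_1$ on $\Omega_1^{-\ve}$. By invariance, $\Delta u_\ve$ has the same mass there. Hence $\Delta u$ has mass at most $M^CN_1$ on $\Omega_1^{-2\ve}$. On $\Omega_1^{-3\ve}$ we obtain
$$
|\partial\bar\partial u_\ve|\le M^CN_1,\qquad\int|u-u_\ve|\le M^CN_1.
$$
For $p\in\{0\}\times[0,1]^l$ let $S_p$ be the translation by $p$. Cartan's formula shows that
$$
S_p^*d^cu_\ve-d^cu_\ve-\int_0^1S_{\tau p}^*\,\iota_p\,dd^cu_\ve\,d\tau
$$
is exact. Averaging over $p$, we see that on $\Omega_1^{-3\ve}$ the form $d^c(u_\ve-\bar u)$ is the sum of an exact form and a form bounded by $M^CN_1$. By (F2) there is a holomorphic function $\chi$ with $|u_\ve-\bar u-\im\chi|\le M^CN_1$ on $\tilde\Omega:=\Omega_1^{-4\ve}$.

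Choose $\tilde\beta\in\ZZ^l$ nearest to $\beta$, and define $\tilde\psi:=\chi+\psi(w)+\tilde\beta\cdot t$, a holomorphic map $\tilde\Omega\ra T_1$. Then
$$
u-\im\tilde\psi=(u-u_\ve)+(u_\ve-\bar u-\im\chi)+v+(\beta-\tilde\beta)\cdot\im t,
$$
and each term on the right has $L^1(\tilde\Omega)$-norm at most $M^C(1+N)$. The set $\tilde\Omega$ is admissible and contains $f(B_{b-\delta})^\ve$. This proves (ii).
\end{proof}

\section{Proof of Theorem \ref{koebe}}\label{reduction}

We complete the induction step for Theorem \ref{general}. Write $\exp_p$ and $\log_p$ for the $p$-fold iterates of $\exp$ and $\log$. The letter $E$ will denote numbers of the form $\exp_p(1/\delta)$, where $p$ depends only on $n$ and may change at each occurrence.

By a \emph{$k$-modification} of an admissible map $F$ on $B_r$ we mean an admissible map on a ball $B_{r'}$, $r-C\delta\le r'\le r$, with the same last $n-k$ components and the same function $|\det F'|$.

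\begin{proposition}\label{step}
Let $F$ satisfy {\rm (\ref{standing})} with $r\ge1/2+C\delta$. Let $0\le k\le n$, and suppose that the vector of the first $k$ components of $F$ is bounded by $W$.

{\rm (A)} There is a $k$-modification such that either its first $k$ components are bounded by $E(\log W)^C$, or $k<n$ and they are $(r-C\delta,EW^C)$-controlled.

{\rm (B)} There is a $k$-modification whose first $k$ components are $(r-C\delta,EW^C)$-controlled.
\end{proposition}

Let us first deduce Theorem \ref{general}. Let $F:B_1\ra\CC^n$ be admissible and put $J:=\det F'$. Choose $x_0$ maximizing $(1/2-|x|)^n|J(x)|$ on $\overline B_{1/2}$, and put $\rho:=(1/2-|x_0|)/2$. On the ball of radius $\rho$ about $x_0$ we have $0<|J|\le2^n|J(x_0)|$. Harnack's inequality for $\log(2^n|J(x_0)|/|J|)$ gives $|J|\ge c|J(x_0)|$ on the concentric ball of radius $\rho/2$. Thus $x\mapsto F(x_0+\rho x/2)$ is a bounded admissible map on $B_1$ whose Jacobian has modulus at least $c|J(0)|$ everywhere. It therefore suffices to bound $|J(0)|$ for bounded maps that satisfy (\ref{standing}) with $r=1$.

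For $k=n$ only the first alternative of (A) is possible. So there are $p$ and $C_2$, depending only on $n$, such that a map bounded by $M$ on $B_r$ can be replaced by one bounded by $\exp_p(1/\delta)(\log M)^{C_2}$ on $B_{r-C_2\delta}$. The new map is admissible and has the same $|J|$. With
$$
\delta=\delta(M):=1/\log_{p+1}M
$$
the new bound is $M':=(\log M)^{C_2+1}$.

Choose $M_0=M_0(n)$ so large that $\delta(M)\le1/(16C_2)$ and $\delta(M')\ge2\delta(M)$ for all $M\ge M_0$. Starting from $r=1$, repeat the replacement while the current bound is at least $M_0$. The numbers $\delta$ at least double each time and never exceed $\delta(M_0)$. Hence the process stops, and the total decrease of the radius is at most $2C_2\delta(M_0)<1/4$. We end with a map bounded by $M_0$ on $B_{3/4}$ that has the original value of $|J(0)|$. The Cauchy estimates give $|J(0)|\le C$. This proves Theorem \ref{general}, and with it Theorem \ref{koebe}.

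\begin{proof}[Proof of Proposition \ref{step}]
We use induction on $k$; the case $k=0$ is trivial. The number of operations below is bounded in terms of $n$, and each decreases the radii by at most $C\delta$.

To prove (A), suppose that for some $0\le i<k$ we have a $k$-modification whose first $i$ components are bounded by $E(\log W)^C$ and whose next $k-i$ components are bounded by $EW^C$. For $i=0$ the map $F$ itself will do. By (B) for $i$, we can make the first $i$ components controlled with a constant $\Lambda=E(\log W)^C$, leaving the others unchanged. Apply Proposition \ref{dichotomy} with $t$ the next $k-i$ components and $M=EW^C\ge\Lambda$.

Alternative (ii) of that proposition is the second alternative of (A). In alternative (i) the $(i+1)$-st component becomes bounded by $(\Lambda\log M)^C\le E(\log W)^C$, and we continue with $i+1$ in place of $i$. If we reach $i=k$, we have the first alternative of (A).

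To prove (B), apply (A). If the first alternative occurs, apply (A) again with $E(\log W)^C$ in place of $W$. If the second alternative occurs at either stage, we are done. Otherwise the first $k$ components are bounded by $W_2:=E(\log\log W)^C$. By Proposition \ref{crude} they are controlled with constant
$$
\exp(W_2^C)\le\exp\bigl(E+(\log\log W)^C\bigr)\le EW.
$$
Here we used $xy\le x^2+y^2$ and then $(\log\log W)^C\le\log W+C'$, with $C'$ depending only on $n$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{volume}}\label{final}

\begin{proof}[Proof of Theorem \ref{volume}]
Let $\varphi$ be an automorphism of $T_n$, and write $\varphi^*\omega=J\omega$. Suppose that $|J(p)|>1$ at some point $p$. After composing with a translation we may assume that $\varphi(p)=p$. The ball of radius $1/4$ about $p$ is Runge in $T_n$, since it is a convex subset of a product of Runge discs. So the maps
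$$
F_j(x):=\varphi^j(p+x/4),\qquad x\in B_1,\quad j=1,2,\dots,
$$
are embeddings with Runge images. Their Jacobians at $0$ have modulus $4^{-n}|J(p)|^j\ra\infty$, which contradicts Theorem \ref{koebe}.

Hence $|J|\le1$, and $J$ is constant by Liouville's theorem. The form $\omega$ has a non-zero integral over $\RR^n/\ZZ^n$, and $\varphi$ acts on $H_n(T_n,\ZZ)\simeq\ZZ$ by $\pm1$. Therefore $J=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{volume} and continuity, the flow of a complete holomorphic vector field on $T_n$ preserves $\omega$. The divergence-free fields form a closed Lie subalgebra, which therefore contains the closure of $V^c_{\mathcal O}(T_n)$.

For the known converse, expand a holomorphic vector field in its Fourier series
$$
\sum_{\lambda\in\ZZ^n}e^{2\pi i\lambda\cdot z}\,\Bigl(a_\lambda\cdot\frac{\partial}{\partial z}\Bigr),\qquad a_\lambda\in\CC^n,
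$$
which converges uniformly on compact sets. The field is divergence-free exactly when $a_\lambda\cdot\lambda=0$ for all $\lambda$. In that case $\lambda\cdot z$ is constant along the orbits of the term with index $\lambda$, so each term is complete. Since $e^{2\pi iz_1}\partial/\partial z_1$ has non-zero divergence, the density property fails. This proves (i).

By \cite{KK2}, on a connected affine homogeneous space of a linear algebraic group, other than a line or a torus, the complete algebraic vector fields generate the Lie algebra of all algebraic vector fields. The latter is dense in $V_{\mathcal O}(X)$, which gives (ii).
\end{proof}

\begin{remark}\label{surfaces}
The density property also fails for every Stein manifold $X$ that has $(\CC^*)^n$ as an unramified covering. Complete fields lift to complete fields, so every element of the closure of $V^c_{\mathcal O}(X)$ has a divergence-free lift. But if $\xi\in V_{\mathcal O}(X)$, $f\in{\mathcal O}(X)$ and $\xi(f)\not\equiv0$, then the lifts of $\xi$ and $f\xi$ cannot both be divergence-free.

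An example is the complexified Klein bottle, the quotient of $T_2$ by $(z_1,z_2)\mapsto(z_1+1/2,-z_2)$. It is homogeneous under the solvable group generated by the flows of $\partial/\partial z_1$ and $e^{2\pi iz_1}\partial/\partial z_2$. By the classification in \cite{HL}, the other Stein surfaces homogeneous under a complex Lie group are $\CC^2$, $\CC\times\CC^*$, $(\CC^*)^2$, the affine quadric, and the complement of a smooth conic in the projective plane. All of these fall under Theorem \ref{main}. Thus exactly two of the surfaces considered in \cite{HI} lack the density property: $(\CC^*)^2$ and the complexified Klein bottle.
\end{remark}

\begin{thebibliography}{ABFP}

\bibitem[A]{A} Anders\'en, E., Complete vector fields on $(\CC^*)^n$, {\it Proc. Amer. Math. Soc.} 128 (2000), 1079--1085.

\bibitem[AL]{AL} Anders\'en, E. and Lempert, L., On the group of holomorphic automorphisms of $\CC^n$, {\it Invent. Math.} 110 (1992), 371--388.

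\bibitem[ABFP]{ABFP} Arosio, L., Benini, A. M., Forn{\ae}ss, J. E. and Peters, H., A holomorphic automorphism of $\CC^2$ with a dense proper basin of attraction, arXiv:2612.23423.

\bibitem[D]{D} Demailly, J.-P., Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, {\it Ann. Sci. \'Ecole Norm. Sup.} 15 (1982), 457--511.

\bibitem[DDK]{DDK} Donzelli, F., Dvorsky, A. and Kaliman, S., Algebraic density property of homogeneous spaces, {\it Transform. Groups} 15 (2010), 551--576.

\bibitem[DS]{DS} Duval, J. and Sibony, N., Polynomial convexity, rational convexity, and currents, {\it Duke Math. J.} 79 (1995), 487--513.

\bibitem[FS]{FS} Forn{\ae}ss, J. E. and Sibony, N., Oka's inequality for currents and applications, {\it Math. Ann.} 301 (1995), 399--419.

\bibitem[FK]{FK} Forstneri\v c, F. and Kutzschebauch, F., The first thirty years of Anders\'en--Lempert theory, {\it Anal. Math.} 48 (2022), 489--544; arXiv:2111.08802.

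\bibitem[H]{H} H\"ormander, L., {\it An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem[HI]{HI} Huckleberry, A. and Isaev, A., Infinite-dimensionality of the automorphism groups of homogeneous Stein manifolds, {\it Math. Ann.} 344 (2009), 279--291; arXiv:0806.0693.

\bibitem[HL]{HL} Huckleberry, A. and Livorni, E., A classification of homogeneous surfaces, {\it Canad. J. Math.} 33 (1981), 1097--1110.

\bibitem[KK1]{KK1} Kaliman, S. and Kutzschebauch, F., Criteria for the density property of complex manifolds, {\it Invent. Math.} 172 (2008), 71--87.

\bibitem[KK2]{KK2} Kaliman, S. and Kutzschebauch, F., Algebraic (volume) density property for affine homogeneous spaces, {\it Math. Ann.} 367 (2017), 1311--1332; arXiv:1507.07604.

\bibitem[Ki]{Ki} Kiselman, C. O., The partial Legendre transformation for plurisubharmonic functions, {\it Invent. Math.} 49 (1978), 137--148.

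\bibitem[LLL]{LLL} Lenstra, A. K., Lenstra, H. W. and Lov\'asz, L., Factoring polynomials with rational coefficients, {\it Math. Ann.} 261 (1982), 515--534.

\bibitem[Le]{Le} Levin, B. Ya., {\it Distribution of Zeros of Entire Functions}, revised ed., Amer. Math. Soc., 1980.

\bibitem[LZ]{LZ} Lin, Z. and Zhou, X., Subgroups generated by simple holomorphic automorphisms of $(\CC^*)^n$, arXiv:2612.34141.

\bibitem[N]{N} Nishimura, Y., Applications holomorphes injectives \`a jacobien constant de deux variables, {\it J. Math. Kyoto Univ.} 26 (1986), 697--709.

\bibitem[RR]{RR} Rosay, J.-P. and Rudin, W., Holomorphic maps from $\CC^n$ to $\CC^n$, {\it Trans. Amer. Math. Soc.} 310 (1988), 47--86.

\bibitem[TV]{TV} T\'oth, \'A. and Varolin, D., Holomorphic diffeomorphisms of semisimple homogeneous spaces, {\it Compos. Math.} 142 (2006), 1308--1326.

\bibitem[V]{V} Varolin, D., The density property for complex manifolds and geometric structures, {\it J. Geom. Anal.} 11 (2001), 135--160.

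\end{thebibliography}

\end{document}
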